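# Simple symmetric Venn diagrams exist for every prime

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $n$ we construct a smooth convex closed curve whose $n$ rotations through multiples of $2\pi/n$ form a Venn diagram with no three curves through a point. Simple symmetric Venn diagrams were previously known only for the primes $n\le 23$, and convex ones only for $n\le 13$. The construction is explicit and uses no computer. It applies the mirroring construction for rhombic strips locally and recursively, guided by a decomposition of binary necklaces into blocks.

## 1. Introduction

An *$n$-Venn diagram* is a family of $n$ simple closed curves in the plane, meeting in finitely many points, with the following property. For every subset $S$ of the curves, the region inside the curves of $S$ and outside all the others is nonempty and connected. The *rank* of this region is $|S|$. The diagram is

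- *simple* if every intersection point is a crossing of exactly two curves;
- *symmetric* if its curves are the rotations of one curve through the multiples of $2\pi/n$ about a point;
- *monotone* if every region of rank $0<k<n$ is adjacent to regions of ranks $k-1$ and $k+1$.

Every diagram made of convex curves is monotone [5].

### Previous results

A symmetric diagram with $n\ge2$ curves can exist only if $n$ is prime. This is due to Henderson [12], and the proof was completed by Wagon and Webb [17]. Circles give simple symmetric diagrams for $n=2,3$. Grünbaum [9] found one for $n=5$, and Grünbaum [10] and Edwards [7] found examples for $n=7$.

Hamburger [11] found a non-simple symmetric diagram for $n=11$. Griggs, Killian and Savage [8] then constructed symmetric diagrams for all primes, but theirs have only $\binom{n}{\lfloor n/2\rfloor}$ intersection points, whereas a simple diagram has $2^n-2$. Killian, Ruskey, Savage and Weston [14] raised this number to asymptotically at least $2^{n-1}$.

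Further simple examples were found by computer. Mamakani and Ruskey [15] found monotone ones for $n=11,13$. In 2026, Dzoba [6] found non-monotone ones for $n=17,19,23$. Whether simple symmetric diagrams exist for all primes has remained open; see Ruskey, Savage and Wagon [16], Kahle [13, Question 2.1], and [3, 6]. No infinite family was known.

### New results

**Theorem 1.** *For every prime $n$ there is a simple symmetric $n$-Venn diagram. It can be chosen to be monotone and to consist of smooth convex curves.*

Thus, for $n\ge 2$, a simple symmetric $n$-Venn diagram exists if and only if $n$ is prime. Existence is new for every prime $n\ge29$, and the monotone and convex statements are new for every prime $n\ge17$.

The construction gives doubly exponentially many diagrams. Call two diagrams *isomorphic* if a homeomorphism of the plane carries the curves of one to the curves of the other.

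**Theorem 2.** *Let $n\ge17$ be prime and $m=\lfloor (n-16)/7\rfloor$. There are at least $2^{2^m}/n!$ pairwise non-isomorphic diagrams with the properties in Theorem 1.*

### Method

A *rhombic strip* [1] is a planar spanning subgraph of the cover graph of a graded poset, all of whose faces are diamonds. Behrooznia, Brenner, Merino, Mütze, Rieck and Verciani [2] build rhombic strips by joining a strip to a mirrored copy of itself along a chain. They also point out that rhombic strips of the Boolean lattice are dual to monotone Venn diagrams.

We take this mirroring idea as our main tool. Mirroring a whole diagram singles out one curve, which is incompatible with rotational symmetry. We instead mirror along a short segment of an existing curve (Lemma 4). Both mirror images contain further such segments, so the operation can be repeated with other curves as mirrors. Section 4 gives a set of necklace representatives that this recursion generates exactly.

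Related mirror operations appear in the crosscut symmetry of [15] and in the ladder lemma of [4]. The one-swap case of Lemma 4 is a lens insertion, one of the local moves used in [6]. Classifying necklaces by a cyclic sequence of block lengths is an idea from [8]. Our blocks differ from theirs in that each contains a free bit, which supplies the mirror.

### Notation

From now on $n\ge5$ is prime. We write $[p,q]=\{p,\dots,q\}$, which is empty if $q<p$. We identify a subset of $[1,m]$ with its characteristic binary word of length $m$. Juxtaposition of words, or of sets of words, means concatenation.

Let $\rho$ be the rotation $i\mapsto i+1 \pmod n$. It acts on words of length $n$. Since $n$ is prime, every nonconstant word has an orbit of size $n$.

## 2. Sweeps

An *ordering* is a sequence of distinct integers, called letters. We regard its prefixes as sets. A *swap* exchanges two adjacent letters. It changes exactly one prefix, and we say that it *creates* the new prefix.

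A *sweep* is a finite sequence of swaps starting from a given ordering. Its *content* is the multiset of the sets that it creates.

The next lemma is the standard wiring-diagram description of monotone diagrams (compare [4, 15]). We include a proof that gives symmetry and convexity together.

**Lemma 3.** *Suppose that some sweep from $(1,2,\dots,n)$ to $(3,\dots,n,1,2)$ has a content consisting of exactly one member of each orbit of nonconstant words, each with multiplicity one. Then there is a simple, symmetric, monotone $n$-Venn diagram of smooth convex curves.*

*Proof.* Let the sweep have $N$ swaps. Its last ordering is obtained by applying $\rho^2$ to each letter of its first. We can therefore concatenate its images under $\rho^0,\rho^2,\dots,\rho^{2(n-1)}$. This gives a closed sequence of orderings
$$\pi_0,\pi_1,\dots,\pi_{nN}=\pi_0,\qquad \pi_{t+N}=\rho^2\pi_t .$$
Since $n$ is odd, these powers are all the powers of $\rho$. So the closed sweep creates every nonempty proper subset of $[1,n]$ exactly once.

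Fix a smooth bijection $\varphi$ of the real unit interval, with positive derivative in the interior and all derivatives zero at both ends. Put $\theta_t=2\pi t/(nN)$. Let $f_i(\theta_t)$ be the position of the letter $i$ in $\pi_t$, and for $0\le \xi\le1$ set
$$f_i\big((1-\xi)\theta_t+\xi\theta_{t+1}\big)=(1-\varphi(\xi))f_i(\theta_t)+\varphi(\xi)f_i(\theta_{t+1}).$$
Each $f_i$ is smooth and $2\pi$-periodic, and $f_{i+2}(\theta+2\pi/n)=f_i(\theta)$, with indices modulo $n$.

Let $C_i$ be the curve with polar equation $r=R-f_i(\theta)$. For large $R$ we have $r>0$ and $r^2+2(r')^2-rr''>0$. Hence $C_i$ is a simple closed curve of positive curvature, and is convex. Rotation through $2\pi/n$ carries $C_i$ to $C_{i+2}$, so the family is symmetric. Between the angles $\theta_t$ and $\theta_{t+1}$ there is exactly one intersection point, a transversal crossing of the two curves whose letters are swapped.

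Let $S$ be a nonempty proper subset of $[1,n]$. Its region is given by
$$\max_{i\in S}f_i(\theta)<R-r<\min_{i\notin S}f_i(\theta).$$
The angles at which the left bound is smaller than the right bound form one open arc for each swap creating $S$. There is exactly one such swap, so the region is nonempty and connected. The regions inside all curves and outside all curves are given by $r<R-\max_i f_i(\theta)$ and $r>R-\min_i f_i(\theta)$. They are also nonempty and connected.

Finally, a ray from the origin that avoids the crossings meets regions of ranks $n,n-1,\dots,0$ in this order. Every region is met by such a ray, so the diagram is monotone. ∎

## 3. Local mirroring

A *slide* of a letter $a$ across a nonempty sequence $w$ consists of the $|w|$ consecutive swaps that take
$$(\alpha,a,w,\beta)\quad\text{to}\quad(\alpha,w,a,\beta),$$
or the reverse. We say that $\alpha$ is *in front*, and we also write $\alpha$ for its set of letters. The sets created are as follows.

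- A slide to the right creates $\alpha\cup P$ for each nonempty prefix $P$ of $w$.
- A slide to the left creates $\alpha\cup\{a\}\cup P$ for each prefix $P$ of $w$ other than $w$ itself, including $P=\emptyset$.

Slides in a sweep are *disjoint* if they share no swap.

Suppose we are given a slide of $a$ across $w$, and a sweep $\sigma$ from the ordering $w$ to an ordering $w'$. To *mirror $\sigma$ at the slide* is to replace the slide by the following three parts:

1. perform $\sigma$ on the segment $w$;
2. slide $a$ across $w'$, in the original direction;
3. perform $\sigma$ backwards, restoring $w$.

The orderings at the beginning and end are unchanged, so this replacement can be made inside any longer sweep. In the language of [2], parts 1 and 3 are two mirror copies of a strip, and part 2 joins them along a chain.

**Lemma 4 (mirroring).** *Let $X$ be the content of $\sigma$. Mirroring $\sigma$ at a slide of $a$, with $\alpha$ in front, adds to the content exactly the sets*
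$$\alpha\cup S\quad\text{and}\quad \alpha\cup\{a\}\cup S\qquad(S\in X),$$
*counted with multiplicity, and removes nothing from it.*

*Proof.* Let $A$ and $A'$ be the sets of letters preceding $w$ before and after the original slide. Then $\{A,A'\}=\{\alpha,\alpha\cup\{a\}\}$.

Let $\operatorname{Pre}(w)$ be the family of nonempty proper prefixes of $w$, and let $X^-$ be the content of $\sigma$ performed backwards. Each swap replaces one prefix by another, and the reversed swap creates the replaced prefix. Hence, as multisets,
$$\operatorname{Pre}(w)+X=\operatorname{Pre}(w')+X^-. \tag{1}$$

The original slide creates $A'\cup P$ for $P\in\operatorname{Pre}(w)$, and one further set $E$. This set is $\alpha\cup w$ or $\alpha\cup\{a\}$, according to the direction. In either case it does not depend on the order of the letters of $w$.

In the replacement, part 1 creates $A\cup S$ for $S\in X$. Parts 2 and 3 together create $E$ and the sets $A'\cup S$ for $S\in\operatorname{Pre}(w')+X^-$. The claim follows from (1). ∎

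We also use the following immediate consequence of the definition.

> **(M)** A slide in $\sigma$ with $\gamma$ in front gives two slides after mirroring, one in part 1 and one in part 3. They move the same letter across the same sequence, and the sets in front are $\alpha\cup\gamma$ and $\alpha\cup\{a\}\cup\gamma$. Disjoint slides in $\sigma$ give disjoint slides.

## 4. Representatives of the orbits

For $\ell\ge0$ and $d\ge3$ define
$$K_\ell=\{1^p0^{\ell-p}:0\le p\le \ell\},\qquad B_d=\{001,101\}\,K_{d-3}.$$
The words in $B_d$ are the *blocks* of length $d$. So a block consists of a free bit, then $01$, then a nonincreasing word.

A *cyclic factorization* of a word is a way of cutting it, written around a circle, at one or more places so that every piece is a block.

**Lemma 5.** *Every nonconstant word $x$ of length $n$ has exactly one cyclic factorization.*

*Proof.* Read positions modulo $n$. Call $i$ an *ascent* if $x_ix_{i+1}=01$. A cyclic factorization is determined by the set $M$ of the second positions of its blocks. We claim that a set $M$ arises in this way if and only if, for all $i$,
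$$i\in M\iff i\text{ is an ascent and }i+2\notin M. \tag{2}$$

Suppose $M$ comes from a factorization. Each $i\in M$ is an ascent, and $i+2\notin M$ because blocks have length at least 3. Now let $i\notin M$ be an ascent. The only occurrence of $01$ within a block starts at its second position. So $i$ is the last position of a block, and $i+2\in M$. This proves (2).

Conversely, suppose (2) holds. Since $x$ has an ascent, $M$ is nonempty. Let $i<i'$ be cyclically consecutive elements of $M$, where $i'=i+n$ if $|M|=1$. Two ascents cannot be adjacent, and (2) excludes $i'=i+2$. Hence $i'\ge i+3$.

If $i<j\le i'-3$, then neither $j$ nor $j+2$ is in $M$, so $j$ is not an ascent by (2). Thus $x_{i+1}\cdots x_{i'-2}$ is nonincreasing, and $x_{i-1}x_i\cdots x_{i'-2}$ is a block. These blocks form a cyclic factorization, which proves the claim.

It remains to show that (2) has exactly one solution. Choose a position $i_0$ that is not an ascent. At $i_0$, condition (2) says only that $i_0\notin M$. Since $n$ is odd, the positions $i_0-2,i_0-4,\dots,i_0-2(n-1)$ are all the other positions. Condition (2) decides their membership one after another. ∎

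By a *composition* we mean a sequence $c=(c_1,\dots,c_k)$ of integers, each at least 3, with sum $n$. Put
$$B(c)=B_{c_1}B_{c_2}\cdots B_{c_k}.$$
By Lemma 5, these sets are pairwise disjoint.

From each class of compositions under cyclic shifts, choose one member **whose last part is a largest part**. Ties may be broken arbitrarily. Let $\mathcal C$ be the set of chosen compositions, and put
$$F=\bigcup_{c\in\mathcal C}B(c).$$

**Lemma 6.** *The set $F$ consists of exactly one member of each orbit of nonconstant words.*

*Proof.* Every word in $F$ is nonconstant. Let $x$ be a nonconstant word whose cyclic factorization has $k$ blocks. By Lemma 5, a rotation of $x$ lies in $F$ exactly when it starts at the beginning of one of these blocks and the resulting sequence of block lengths is in $\mathcal C$.

The $k$ possible sequences are distinct. Otherwise the sequence would be a $t$-fold repetition for some $t>1$, so $t$ would divide $n$ and satisfy $t\le k\le n/3$. This is impossible for a prime $n$. Exactly one of the $k$ sequences is therefore in $\mathcal C$. ∎

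For $k\ge2$, the *parent* of $(c_1,\dots,c_k)$ is $(c_1,\dots,c_{k-2},c_{k-1}+c_k)$. The *children* of $c$ are the members of $\mathcal C$ whose parent is $c$.

**Lemma 7.** *Let $c=(c_1,\dots,c_k)\in\mathcal C$.*

(a) *If $k\ge2$, then the parent of $c$ is in $\mathcal C$.*

(b) *If $c$ has children, then there is an integer $Y$ with $3\le Y<c_k-3$ such that they are exactly*
$$(c_1,\dots,c_{k-1},\,y,\,c_k-y),\qquad 3\le y\le Y.$$

*Proof.* A composition whose last part is strictly larger than all its other parts must belong to $\mathcal C$. This gives (a).

For (b), let $Y$ be the largest value of $y$ that gives a child. If $3\le y<Y$, then
$$c_k-y>c_k-Y\ge\max(c_1,\dots,c_{k-1},Y).$$
So $y$ also gives a child. Finally, $c_k-Y\ge4$, because otherwise all parts of that child would equal 3, and 3 would divide $n$. ∎

## 5. Splitting the last block

We now show how to generate the words of all children of a composition. First we work on the letters $1,\dots,L$.

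For $3\le y<L$, let $G_y=K_{y-3}B_{L-y+3}$. Its elements are the distinct words
$$g_y(p,s,q)=1^p\,0^{y-3-p}\;s\;0\;1^{q-y+1}\,0^{L-q},$$
where $0\le p\le y-3$, $s\in\{0,1\}$ and $y\le q\le L$. As a set, $g_y(p,s,q)$ is $[1,p]\cup[y,q]$, together with the element $y-2$ if $s=1$.

Let $H_y\subseteq G_y$ consist of the words with $p=0$ or $q=L$. Also put
$$v_y=(y+1,\dots,L,\,1,\dots,y-3).$$

**Lemma 8.** *Let $3\le Y<L$. There is a sweep $\sigma$ starting from $(1,\dots,L)$ with content $H_3+H_4+\dots+H_Y$. For each $y\in[3,Y]$ it contains a slide of $y-2$ across $v_y$ with only the letter $y$ in front. These slides are pairwise disjoint.*

*Proof.* Write $\omega_y=(y,\dots,L,1,\dots,y-1)$ and $w_y=(y,v_y)$. Then
$$\omega_{y-2}=(y-2,\;y-1,\;w_y),\qquad \omega_y=(w_y,\;y-2,\;y-1).$$
Split $H_y$ into $H_y^0$ and $H_y^1$ according to the value of $s$. The members of $H_y^0$ are the nonempty prefixes of $w_y$. Adding $y-2$ to each of them gives $H_y^1$.

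Let $t_y=[1,L]\setminus\{y-1\}$, the largest member of $H_y^1$. Then
$$\operatorname{Pre}(\omega_y)=H_y^0\cup\{t_y\}. \tag{3}$$
The sweep starts at $\omega_1$, goes up through the odd values of $y$, and comes down through the even values.

*Going up.* For each odd $y=3,5,\dots$ with $y\le Y$, pass from $\omega_{y-2}$ to $\omega_y$ as follows.

- Slide $y-1$ to the right across $w_y$. This creates $H_y^1$.
- Slide $y-2$ to the right across $w_y$. This creates $H_y^0$.

The second slide, without its first swap, is the required slide across $v_y$. If $Y=3$, we stop here.

*Turning.* Let $y$ be the largest odd number and $z$ the largest even number not exceeding $Y$. We are at $\omega_y$, and $z=y\pm1$. If $z=y+1$, slide the first letter to the end. If $z=y-1$, slide the last letter to the beginning. In both cases we reach $\omega_z$ and create exactly $\operatorname{Pre}(\omega_z)$.

*Going down.* For $y=z,z-2,\dots,4$, we are at $\omega_y=(y,v_y,y-2,y-1)$ and have just created $\operatorname{Pre}(\omega_y)$. Proceed as follows.

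- Slide $y-2$ to the left across $v_y$. This is the required slide. It creates $H_y^1\setminus\{t_y\}$, which completes $H_y$ by (3). If $y=4$, stop.
- Otherwise swap the first two letters, reaching $(y-2,w_y,y-1)$. Then slide $y-1$ to the left across $w_y$, reaching $\omega_{y-2}$. This creates $\{y-2\}$ and the sets $\{y-2,y-1\}\cup P$ for all prefixes $P\ne w_y$ of $w_y$. These sets are exactly $\operatorname{Pre}(\omega_{y-2})$.

Thus each $H_y$ is created once, and nothing else is created. ∎

For example, when $L=8$ and $Y=5$, the sweep is as follows, with one slide per arrow:
$$12345678\to13456782\to34567812\to35678124\to56781234\to45678123\to42567813.$$

We return to orderings of $[1,n]$. A *terminal slide of length $L$* is a slide, in either direction, across the sequence $(n-L+1,\dots,n)$. If it moves the letter $a$ and has $\alpha$ in front, its two *feet* are $\alpha$ and $\alpha\cup\{a\}$, regarded as binary words of length $n-L$.

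**Lemma 9 (splitting).** *Let $3\le Y<L$. A terminal slide of length $L$ with feet $u_0,u_1$ can be replaced by a sweep with the same first and last orderings, such that the following hold.*

(i) *The content increases by exactly the words of $\{u_0,u_1\}G_y$ for $3\le y\le Y$, each once.*

(ii) *The replacement contains a family of pairwise disjoint terminal slides. For each $y\in[3,Y]$, the feet of the slides of length $L-y$ in this family are the words of*
$$\{u_0,u_1\}\,K_{y-3}\,\{001,101\},$$
*each occurring once.*

*Proof.* Within this proof, call the last $L$ letters $1,\dots,L$. Sets of the other letters are written as words $u$ of length $n-L$.

*First mirroring.* Mirror the sweep $\sigma$ of Lemma 8 at the given slide. By Lemma 4, this adds $\{u_0,u_1\}H_y$ to the content for every $y\in[3,Y]$.

By (M), for each $u\in\{u_0,u_1\}$ and each $y\in[3,Y]$ we obtain a slide $T(u,y)$ of $y-2$ across $v_y$. The letters in front are those of $u$, together with $y$. All these slides are pairwise disjoint.

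*Second mirroring.* Fix $u$ and $y$. Put $\lambda=(y+1,\dots,L)$, so that $v_y=(\lambda,1,\dots,y-3)$. Let $\tau$ be the sweep that starts at $v_y$ and slides $p$ to the left across $\lambda$, for $p=1,\dots,y-3$ in turn. It is empty if $y=3$. It ends at $(1,\dots,y-3,\lambda)$, and its content consists of the sets
$$[1,p]\cup[y+1,q],\qquad 1\le p\le y-3,\quad y\le q<L.$$
Mirror $\tau$ at $T(u,y)$. By Lemma 4, this adds the words $u\,g_y(p,s,q)$ with $p\ge1$, $q<L$ and $s\in\{0,1\}$. These are exactly the words of $u(G_y\setminus H_y)$. Doing this for all $u$ and $y$ proves (i).

*The new terminal slides.* Again fix $u$ and $y$, and put
$$e(p,s)=u\;1^p0^{y-3-p}\;s\,01\qquad(0\le p\le y-3,\ s\in\{0,1\}).$$
A slide across $\lambda$ is a terminal slide of length $L-y$. The sweep that replaced $T(u,y)$ contains the following pairwise disjoint slides across $\lambda$.

- For each $1\le p\le y-3$ and each $s$, property (M) gives a slide of $p$ with feet $e(p-1,s)$ and $e(p,s)$.
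- The middle slide, of $y-2$ across $(1,\dots,y-3,\lambda)$, contains a slide across $\lambda$ with feet $e(y-3,0)$ and $e(y-3,1)$.

Select all slides of the first kind with $p$ odd. If $y-3$ is even, also select the slide of the second kind. Every word $e(p,s)$ is then a foot of exactly one selected slide. Slides selected for different pairs $(u,y)$ lie in the replacements of disjoint slides, so they are disjoint. This proves (ii). ∎

## 6. Proof of Theorem 1

Circles settle the cases $n=2,3$, so let $n\ge5$. Let $\mathcal C_k$ be the set of members of $\mathcal C$ with $k$ parts. For $c\in\mathcal C_k$ put
$$U(c)=B_{c_1}\cdots B_{c_{k-1}}\{001,101\},\qquad\text{so that}\qquad B(c)=U(c)\,K_{c_k-3}.$$

We prove by induction on $k$ that there is a sweep from $(1,\dots,n)$ to $(3,\dots,n,1,2)$ with the following two properties.

- **(A)** Its content consists of the words of $B(c)$ for $c\in\mathcal C_1\cup\dots\cup\mathcal C_k$, each once.
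- **(B)** It contains a family of pairwise disjoint terminal slides, each assigned to a member of $\mathcal C_k$. For every $c\in\mathcal C_k$, the slides assigned to $c$ have length $c_k-3$, and their feet are the words of $U(c)$, each once.

*Base case.* We have $\mathcal C_1=\{(n)\}$. Starting from $(1,\dots,n)$, slide 2 to the right across $(3,\dots,n)$. Then slide 1 to the right across $(3,\dots,n)$. This reaches $(3,\dots,n,1,2)$.

The sets created are $\{1\}\cup[3,q]$ and $[3,q]$ for $3\le q\le n$, which are exactly the words of $B_n$. The second slide, without its first swap, is a terminal slide of length $n-3$ with feet $001$ and $101$. So (A) and (B) hold for $k=1$.

*Induction step.* For every $c\in\mathcal C_k$ that has children, let $L=c_k-3$ and take $Y$ from Lemma 7(b). Apply Lemma 9 to every slide assigned to $c$. All the slides involved are disjoint, so the replacements do not interfere with one another.

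For the child $c'=(c_1,\dots,c_{k-1},y,c_k-y)$, the definitions give
$$B(c')=U(c)\,G_y,\qquad U(c')=U(c)\,K_{y-3}\,\{001,101\}.$$
The feet of the slides assigned to $c$ run through $U(c)$ once. By Lemma 9(i), the words added are therefore exactly those of $B(c')$ for the children $c'$ of $c$, each once.

Assign to $c'$ the new slides of length $L-y=(c_k-y)-3$ given by Lemma 9(ii). Their feet run through $U(c')$ once. By Lemma 7(a), every member of $\mathcal C_{k+1}$ is a child of exactly one member of $\mathcal C_k$. Hence (A) and (B) hold for $k+1$.

For $k=\lfloor n/3\rfloor$, the content is $F$, with each word occurring once. Lemmas 6 and 3 now give Theorem 1. ∎

**Example.** For $n=7$ we have $\mathcal C=\{(7),(3,4)\}$. The resulting sweep starts at $1234567$ and consists of the following slides. Sets are written by listing their elements.

| Letter moved | Ordering reached | Sets created |
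|---|---|---|
| 2 | 1345672 | 13, 134, 1345, 13456, 134567 |
| 1 | 3145672 | 3 |
| 5 | 3146752 | 1346, 13467 |
| 4 | 3167452 | 136, 1367 |
| 1 | 3674512 | 36, 367, 3467, 34567 |
| 4 | 3467512 | 346, 34 |
| 5 | 3456712 | 3456, 345 |

These sets represent each of the $(2^7-2)/7=18$ orbits once.

## 7. Proof of Theorem 2

We first show that the diagram, with its curves labelled $1,\dots,n$ as in Lemma 3, determines $\mathcal C$.

Fix $0<k<n$. Join two regions of rank $k$ if they meet at a crossing. This happens exactly when a swap replaces one of the corresponding prefixes by the other. So the resulting graph is a cycle, which lists the $k$-sets in their order of creation. The graph is preserved by label-preserving homeomorphisms of the plane.

The members of $F$ of size $k$ are the $k$-sets created in the first of the $n$ copies of the sweep. They form the path in this cycle from $[1,k]$ to $\rho^2[1,k]$ that avoids $\rho^4[1,k]$, with its first vertex omitted. Thus the labelled diagram determines $F$. Since the sets $B(c)$ are nonempty and pairwise disjoint, $F$ determines $\mathcal C$.

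There are $n!$ ways to label the curves of a diagram. Each isomorphism class therefore arises from at most $n!$ choices of $\mathcal C$.

It remains to count the choices. We have $6\le n-10-7m\le12$, so we can fix a sequence $z$ of 3s and 4s with sum $n-10-7m$. Consider the compositions
$$(5,5,z_1,\dots,z_m,z),\qquad z_i\in\{(3,4),(4,3)\}.$$
They lie in $2^m$ different classes under cyclic shifts, because the pair $5,5$ fixes the starting point. Each of these classes has two members that end in a largest part, and the choices for different classes are independent. So there are at least $2^{2^m}$ choices of $\mathcal C$, and at least $2^{2^m}/n!$ isomorphism classes. ∎
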